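\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Omod}{\mathscr{O}}
\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\shH}{\mathscr{H}}
\newcommand{\shK}{\mathscr{K}}
\newcommand{\shV}{\mathscr{V}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\covol}{covol}
\newcommand{\jump}{\vskip 2mm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
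\numberwithin{equation}{subsection}

\title[The corrected Durfee inequality]{The corrected Durfee inequality for an ICIS up to exponential codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kerner and N\'emethi conjectured a sharp lower bound for the Milnor number of an isolated complete intersection singularity (ICIS) in terms of its geometric genus. We prove it for every ICIS of dimension \(n\) and codimension \(r\) with \(n \geq C \log 2r\), where \(C\) is an absolute constant. The proof compares the order filtration on local cohomology with the Frobenius structure modulo large primes.
\end{abstract}

\maketitle

\renewcommand\thesubsection{\arabic{subsection}}

\subsection{Introduction}

Let \((X,0) \subseteq (\CC^{n+r},0)\) be an ICIS of dimension \(n\), defined by \(r\) equations whose smallest order is \(\ord X \geq 2\). The Gauss-Manin system of a smoothing of \(X\) has generic rank the Milnor number \(\mu\). The last step of the Hodge filtration on the vanishing cohomology has dimension the geometric genus \(p_g\), see \cite{Ste83}. Blanco \cite{Bla25} recently constructed this system from a local cohomology module and its order filtration. Here we use that filtration to study a classical question about these Hodge structures: how large can \(p_g\) be compared with \(\mu\)?

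\jump

Durfee \cite{Dur78} conjectured \(\mu \geq 6p_g\) for surfaces, and \(\mu \geq (n+1)!\,p_g\) was expected in general. Kerner and N\'emethi \cite{KN13} showed that this fails for \(r \geq 2\). For \(n \geq 3\) they proposed the corrected inequality
\begin{equation} \label{eq:KN}
\mu \geq C_{n,r}\, p_g, \qquad C_{n,r} = \binom{n+r-1}{n} \frac{(n+r)!}{r!\, \genfrac{\{}{\}}{0pt}{}{n+r}{r}},
\end{equation}
where the braces denote a Stirling number of the second kind. The constants decrease from \((n+1)!\) to \(2^n\) as \(r\) grows. They cannot be improved, since \(\mu/p_g \to C_{n,r}\) for cones whose equations have a common degree tending to infinity. Kerner and N\'emethi proved \eqref{eq:KN} for homogeneous singularities \cite{KN13}, and for Newton non-degenerate singularities with sufficiently dilated diagrams \cite{KN17}. See \cite{KoN17, Eno21} for surfaces, and \cite{EF26, Yau26} for recent work on hypersurfaces. Our interest is in \(r \geq 2\), and our main result imposes no condition on the equations.

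\begin{theorem} \label{thm:main}
There is an absolute constant \(C\) such that every ICIS with \(n \geq C \log 2r\) satisfies
\[
\mu > C_{n,r}\, p_g.
\]
More generally, this holds whenever \(n \geq C\) and \((\ord X - 1)\, n \geq C \log r\).
\end{theorem}

Thus, in large dimension, the conjecture holds for all codimensions up to \(\exp(n/C)/2\). We do not prove it in the remaining cases. We have not computed \(C\), and the value given by the proof is very large.

\jump

The starting point is an estimate involving the Milnor number \(\mu'\) of a general hyperplane section.

\begin{proposition} \label{prop:weak}
Every ICIS of dimension \(n \geq 3\) satisfies \(C_{n,r}\, p_g \leq \mu + \mu'\).
\end{proposition}

Most of the work goes into removing \(\mu'\), which can be as large as \(\mu\). We do so by two different arguments. When the polar multiplicities of the hyperplane section are small, an analysis along each exceptional divisor improves Proposition~\ref{prop:weak} by a large factor. When they are large, the \(V\)-filtration provides extra sections of local cohomology with low pole order, and a coupling argument carries their contribution to the pole orders that determine \(p_g\).

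\jump

Several ideas come from earlier work. The link between Frobenius powers and differential operators is that of \cite{Bli04, ABL05}, and positive characteristic appears in the study of the Milnor-Tjurina quotient in \cite{MZ26}. The convexity of covolumes is taken from \cite{KK14}. Its combination with a correlation inequality goes back to \cite{KN17} in the non-degenerate case. Lemma~\ref{lem:green} is a variant of Green's restriction theorem \cite{Gre89}, and Proposition~\ref{prop:section} rests on a Hodge-theoretic form of a theorem of Ginsburg \cite{Gin86}.

\jump

The paper proceeds as follows. Section~\ref{sec:icis} fixes the numerical invariants, and Section~\ref{sec:filtrations} treats local cohomology. The convex geometry is developed in Sections~\ref{sec:cones} and~\ref{sec:averages}. Proposition~\ref{prop:weak} is proven in Section~\ref{sec:modp}. The two arguments above occupy Sections~\ref{sec:small} and~\ref{sec:large}, and the latter ends with the proof of Theorem~\ref{thm:main}.

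\subsection{Polar multiplicities of an ICIS} \label{sec:icis}

Put \(N = n+r\). By finite determinacy and specialization, we may assume that the equations \(f_1, \dots, f_r\) are polynomials over \(\overline{\QQ}\). Let \((R,\fm)\) be the local ring of affine \(N\)-space at the origin, \(I = (f_1, \dots, f_r)\) and \(A = R/I\). We fix a general linear form \(z\). A prime marks objects attached to \(X' = X \cap \{z = 0\}\), and a double prime those attached to a general hyperplane section of \(X'\).

\jump

Let \(\pi : Y \to X\) be a log resolution of \(\fm\) which is an isomorphism off the origin. For an exceptional prime divisor \(v\), let \(\omega_v\) be the set of rational functions \(a\) such that \(a\, dx/df_1 \wedge \dots \wedge df_r\) is regular along \(v\). Then
\[
p_g = \dim A/\fa, \qquad \fa = A \cap \bigcap\nolimits_v \omega_v.
\]
For the strict transform \(Y'\) of \(X'\), Grauert-Riemenschneider vanishing makes \(\pi_*\omega_Y(Y') \to \pi_*\omega_{Y'}\) surjective. Since \(z\,\pi_*\omega_Y(Y') \subseteq \pi_*\omega_Y\), we get \(\fa' \subseteq \fa A'\). Hence
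\begin{equation} \label{eq:colon}
\dim\, (\fa : z^c)/\fa = \dim A/(\fa + z^cA) \leq c\, p_g'.
\end{equation}

Let \(y = (y_1, \dots, y_r)\) and \(\xi_i = \sum_j y_j\, \partial f_j/\partial x_i\). Denote by \(M^k \subseteq A[y]_k\) the \(A\)-span of the monomials of degree \(k\) in the \(\xi_i\). We use the following facts from \cite{Gaf96}. The derivatives in the directions of \(\{z=0\}\) generate a reduction of the Jacobian module \(M = M^1\). Its colength is the Buchsbaum-Rim multiplicity \(e\), and the L\^e-Greuel formula gives
\[
\dim A[y]_k/M^k \sim e\, \frac{k^{N-1}}{(N-1)!}, \qquad e = \mu + \mu'.
\]
Let \(e_j\) be this multiplicity for a general linear section of dimension \(j\), and let \(m\) be the multiplicity of \(X\). Set
\[
\phi_j = e_j \Big/ \binom{j+r-1}{j}, \qquad d_j = (\phi_j/m)^{1/j}, \qquad \phi = \phi_n, \quad \phi' = \phi_{n-1}, \quad d = d_{n-1}.
\]

\begin{lemma} \label{lem:green}
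Let \(Q\) be a module of finite length with \(g\) generators over a power series ring in \(j\) variables over an algebraically closed field. Put \(h_j(a) = g\binom{a+j}{j}\) for integers \(a \geq 0\), and \(h_j(a) = 0\) for \(a < 0\). Let \(l\) be a general linear form.
\begin{enumerate}
\item If \(\dim Q \geq h_j(a)\), then \(\dim lQ \geq h_j(a-1)\).
\item If \(j \geq 2\) and \(\dim Q/lQ \geq h_{j-1}(a)\), then \(\dim Q/z^bQ \geq \sum_{i=0}^{b-1} h_{j-1}(a-i)\) for every linear form \(z\) and every \(b\).
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on \(j\). Assume the hypothesis of (2) and take general linear forms \(l_0, l_1, \dots\). The module \(l_0 \cdots l_{i-1}Q/l_0 \cdots l_iQ\) surjects onto \(l_0 \cdots l_{i-1}(Q/l_iQ)\), which has dimension at least \(h_{j-1}(a-i)\) by (1) in \(j-1\) variables. Summing over \(i < b\) and specializing all \(l_i\) to \(z\) gives (2). Summing over \(i \geq 1\) gives (1). If the hypothesis of (2) fails, or if \(j = 1\), then \(\dim Q/lQ \leq h_{j-1}(a)\), and (1) follows from Pascal's rule.
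\end{proof}

\begin{lemma} \label{lem:numerics}
We have \(d \geq \ord X - 1\) and
\[
\frac{\phi'}{\phi} \leq \frac1d, \qquad \frac{e''}{e'} \leq \frac{n-1}{(N-2)d}, \qquad \mu \geq \frac eN.
\]
Moreover, \(\log m \leq 0.955\, rd + 4\) and \(\log m \leq (r+2)(1 + \log(d+1))\).
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:green}(2), with \(b\) large, to \(A[y]_k/M^k\) for the section of dimension \(j\), and let \(k \to \infty\). This gives \(d_j \geq d_{j-1}\). On the curve section, \(e_1\) is the colength of a Jacobian minor, so \(d_1 \geq \ord X - 1\). The bounds on \(d\), \(\phi'/\phi\) and \(e''/e'\) follow. For \(r \geq 2\) we have \(\mu \geq e - e' \geq e\,(1 - n/(N-1)) \geq e/N\). For \(r = 1\) we use \(\mu \geq \mu'\), see \cite{Tei73}.

The delta invariant of the curve section is at most \(e_1/2 \leq mrd/2\). Comparing its local ring with the normalization modulo \(\fm^t\) shows that it is at least \(mt - \binom{r+t}{r+1}\). For \(t = \lceil rd/2 \rceil + 1\) we obtain
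\[
m \leq \binom{r+t}{r+1} \leq x^{-t}(1-x)^{-r-2}, \qquad 0 < x < 1.
\]
Take \(x = 1/3\) and \(x = d/(d+1)\).
\end{proof}

\subsection{Two filtrations on local cohomology} \label{sec:filtrations}

We use a presentation of local cohomology that makes sense in every characteristic:
\[
\shH = R[y] \Big/ \sum\nolimits_j (f_j + \partial/\partial y_j) R[y],
\]
where \(\partial_i\) acts by \(\partial/\partial x_i + \xi_i\). In characteristic zero, \(y^\alpha \mapsto (-1)^{|\alpha|} \alpha!\, f^{-\alpha-\mathbf{1}}\) identifies \(\shH\) with \(H^r_I(R)\), and the filtration \(E_k\) by degree in \(y\) with the order filtration. Since the \(f_j\) form a regular sequence, \(\Gr^E \shH = A[y]\). The \emph{symbol} of an element is its leading term in \(A[y]\). The operator \(\partial_i\) acts on symbols by multiplication by \(\xi_i\).

Let \(\delta\) be the class of \(1\), and let \(\Dmod_k\) be the \(R\)-span of the \(\partial^\gamma\) with \(|\gamma| \leq k\). Put \(F_k = \Dmod_k \delta \subseteq E_k\). Real indices are rounded down. The symbols of \(F_k\) contain \(M^j\) for all \(j \leq k\), and cancellation can produce further symbols. The next result controls this on a hyperplane.

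\begin{proposition} \label{prop:section}
In characteristic zero, and for general \(z\),
\[
\dim E_k/(F_k + zE_k) \geq (e' - e'')\, \frac{k^{N-1}}{(N-1)!} - o(k^{N-1}).
\]
\end{proposition}

\begin{proof}
Let \(B\) be the blow-up of the origin of the ambient space, with exceptional divisor \(\Pi\). The direct image of \(\shH|_{B \setminus \Pi}\) on \(B\) underlies a mixed Hodge module. Off \(\Pi\) its Hodge filtration \(F^H\) is \(E\), because \(X\) is smooth there. Let \(V\) be the \(V\)-filtration along \(\Pi\), and let \(t\) be a local equation of \(\Pi\). By \cite{Sai88, Sai90}, the map \(t : F^H_kV^\alpha \to F^H_kV^{\alpha+1}\) is bijective for large \(\alpha\), and \(F^H\) induces a good filtration on each \(\Gr_V^\beta\).

Choose such an \(\alpha\), and \(c\) such that \(\shV = V^\alpha \otimes \Omod(c\Pi)\) contains \(\delta\). Let \(\shV_k\) consist of the sections of \(\shV\) lying in \(E_k\) off \(\Pi\). The first property shows that \(\shV_k = F^H_kV^\alpha \otimes \Omod(c\Pi)\). The second and Nakayama's lemma show that the sum of the sheaves \(\shK_j = \shV_j/\shV_{j-1}\) is finitely generated over \(\Gr \Dmod_B(\log \Pi)\). The logarithmic vector fields are generated by the \(t\partial_i\), and \(M\) has finite colength. Hence, after enlarging \(c\),
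\[
F_k \subseteq H^0(B, \shV_k(k\Pi)), \qquad \shK_j \subseteq M^j \cdot \Omod((c-j)\Pi).
\]

By finite generation, the sheaves \(\shK_j/t\shK_j\) have finitely many associated points altogether. The strict transform \(B'\) of a general hyperplane avoids them, so no \(\shK_j|_{B'}\) has \(t\)-torsion. Consequently, if an element of the image of \(F_k\) in \(E_k/zE_k\) has symbol \(u \in A'[y]_j\), then \(u\) is a section of \(\shK_j(k\Pi)|_{B'}\). For a general linear form \(l\), the element \(l^{k-j+c}u\) then lies in the integral closure of \(M'^j\). Passing to the integral closure does not change the leading term of the colength. So these symbols form a space of codimension at least
\[
e' \frac{j^{N-2}}{(N-2)!} - (k-j)\, e'' \frac{j^{N-3}}{(N-3)!} - o(k^{N-2}).
\]
Now sum over \(j \leq k\).
\end{proof}

\subsection{Newton-Okounkov cones} \label{sec:cones}

The ring \(A'\) is normal. A flag on an exceptional divisor of \(Y'\) defines a valuation \(\nu'\) on \(A'\) with values in \(\ZZ^{n-1}\) and one-dimensional leaves, whose first coordinate is the order along that divisor. Let \(\cone'\) be the closed cone spanned by its values, see \cite{KK14}. Put \(\cone = \RR_{\geq 0} \times \cone'\) and \(\mathbf{e} = (1,0) \in \cone\).

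Given a non-zero homogeneous \(u \in A[y]\), let \(z^i\) be the largest power of \(z\) dividing it, and let \(ay^\alpha\) be the lexicographically leading term of \(u/z^i\) modulo \(z\). Define
\[
\nu(u) = (\alpha, i, \nu'(a)) \in \RR_{\geq 0}^r \times \cone.
\]
This is additive on products, and the colength of a submodule of \(A[y]_k\) of finite colength is the number of values that it misses. For a subspace \(L \subseteq \shH\), we write \(\nu(L)\) for the set of values of its symbols.

\jump

Let \(\Gamma\) be the closed convex cone spanned by \(\nu(M^\bullet)\). For \(\sigma \geq 0\) let
\[
\Gamma^\sigma = \{ (\alpha,u) \in \RR^r_{\geq 0} \times \cone \ |\ (\alpha, u + \sigma\mathbf{e}) \in \Gamma \}.
\]
The fiber of \(\Gamma^\sigma\) over \(\alpha\) has bounded complement in \(\cone\). Let \(\Phi_\sigma(\alpha)\) be \(n!\) times the volume of this complement, and put \(\Phi = \Phi_0\).

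Suppose that \(G_1, G_2 \subseteq \cone\) are stable under adding \(\cone\) and have bounded complements. Even without convexity,
\begin{equation} \label{eq:BM}
\covol(G_1+G_2)^{1/n} \leq \covol(G_1)^{1/n} + \covol(G_2)^{1/n}.
\end{equation}
Indeed, the radial functions of the complements are subadditive, and Minkowski's inequality applies. In particular, \(\Phi_\sigma(\alpha)^{1/n}\) is sublinear in \((\alpha,\sigma)\).

In the same way, \(M'^\bullet\) and \(\cone'\) define a convex function \(\Phi'\), homogeneous of degree \(n-1\). Elements of \(M'^\bullet\) lift to \(M^\bullet\), so
\begin{equation} \label{eq:layer}
0 \leq \Phi - \Phi_\sigma \leq n\sigma\Phi'.
\end{equation}
Let \(V^k\) be uniformly distributed on the simplex \(\{\alpha \geq 0,\ |\alpha| = k\}\). Counting missing values as in \cite{KK12, KK14} gives
\begin{equation} \label{eq:means}
\EE\,\Phi(V^k) = \phi k^n, \qquad \EE\,\Phi'(V^k) = \phi' k^{n-1}.
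\end{equation}

\subsection{The cube and the simplex} \label{sec:averages}

Let \(U\) be uniformly distributed on \([0,1]^r\), and let \(S = |U|\). Write \(S_q\) for a sum of \(q\) independent uniform variables on \([0,1]\). The generating function of the Stirling numbers gives
\begin{equation} \label{eq:constant}
C_{n,r} = n! \binom{N-1}{n} \Big/ \EE\, S^n.
\end{equation}
A tilde denotes the probability measure with density proportional to \(S^{n-1}\). Put \(\bar k = \widetilde{\EE}\, S\). For \(x \geq 0\) we have
\begin{equation} \label{eq:tails}
\bar k \leq \frac r2 + \frac n4, \qquad \widetilde{\PP}\Big(S \geq \frac r2 + \frac n4 + x\Big) \leq \mathrm{e}^{-4x^2/r}, \qquad \PP\Big(S_q \leq \frac q2 - x\Big) \leq \mathrm{e}^{-2x^2/q}.
\end{equation}
The last bound is Hoeffding's. For the others, integration by parts gives
\[
\EE\,(S - r/2)\,g(S) = \tfrac12\, \EE\, g'(S) \sum U_j(1-U_j),
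\]
and \(\sum U_j(1-U_j) \leq S(1-S/r) \leq r/4\). So, for \(\lambda \geq 0\), the mean of \(S\) with the weight \(g(S) = S^{n-1}\mathrm{e}^{\lambda S}\) is at most \(r/2 + n/4 + \lambda r/8\). Chernoff's bound concludes. The same estimates hold for the weight \(S^n\).

\jump

Sort the coordinates of a point \(\alpha\) of the simplex increasingly, and put
\[
T_j(\alpha) = \alpha_1 + \dots + \alpha_j + (r-j)\alpha_j.
\]
Then \(T_1(V^k), \dots, T_{r-1}(V^k)\) are distributed as the order statistics of \(r-1\) independent uniform variables on \([0,k]\). For sorted \(\alpha, \beta\) with the same sum, let \(\Delta = \alpha - \beta\) and \(D_j = \Delta_1 + \dots + \Delta_j\). The condition \(T(\alpha) \geq T(\beta)\) reads
\begin{equation} \label{eq:order}
D_{j-1} + (r-j+1)\Delta_j \geq 0 \quad \textnormal{for all } j.
\end{equation}
Equivalently, \(D_j/(r-j)\) is non-decreasing for \(0 \leq j < r\). Then all \(D_j \geq 0\), so \(\beta\) majorizes \(\alpha\), written \(\alpha \prec \beta\). Thus every symmetric convex function is a decreasing function of \(T\).

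Call a subset \(\mathcal{E}\) of the simplex \emph{central} if it is defined by upper bounds on symmetric convex functions. Symmetrization and Harris's correlation inequality \cite{Har60} give
\begin{equation} \label{eq:harris}
\EE\,[\varphi(V^k) \mid \mathcal{E}] \leq \EE\, \varphi(V^k) \qquad \textnormal{for every convex } \varphi.
\end{equation}
By the same correlation inequality and Strassen's theorem \cite{Str65}, the conditioned variable can be coupled with \(V^k\) so that its vector \(T\) is at least \(T(V^k)\). This applies to \(U\) given \(S = k\), which is \(V^k\) conditioned on \(\max_j V^k_j \leq 1\). We fix such a coupling \((U,V)\), so that \(V\) is distributed as \(V^S\) given \(S\).

\jump

In the rest of this section \(n\) is larger than an absolute constant. From now on \(o(1)\) refers to \(n \to \infty\), uniformly in \(r\) and \(X\).

\begin{lemma} \label{lem:splitting}
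There are absolute constants \(C_0, c_0 > 0\) with the following property. Let \(\kappa > 0\), and assume either
\begin{enumerate}
\item[(a)] \(r \geq C_0n\) and \(\kappa \leq 0.98\, r/\log r\), or
\item[(b)] \(r \leq C_0n\) and \(\kappa \leq c_0\, r/\log 2r\).
\end{enumerate}
Given \(S \geq 0.49r\), put \(\epsilon = \kappa/S\). Then there are an event \(G\) and a decomposition
\[
U = \epsilon V' + (1-\epsilon)Z, \qquad V' \prec V, \quad Z \prec V,
\]
with \(V' = Z = U\) off \(G\), whose joint law is invariant under permuting coordinates. The law of \(V'\) restricted to \(G\) is at most \(\rho\) times the law of \(V^S\). Define
\[
b(S) = \EE\,[1_{G^c}\Phi'(U) \mid S]\big/\phi' S^{n-1},
\]
and \(b(S) = 1\) for \(S < 0.49r\). Then \(b\) does not depend on \(\kappa\), and \(\widetilde{\EE}\, b \leq \beta\). Here \(\rho = 1 + o(1)\) and \(\beta = \mathrm{e}^{-c_0r}\) in case (a), while \(\rho = 2\) and \(\beta = 1 - c_0\) in case (b).
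\end{lemma}

\begin{proof}
For \(r = 1\) take \(V' = Z = U\) and let \(G\) be the sure event. For \(r \geq 2\) we work with sorted \(U\) and \(V\), and apply a common random permutation at the end. Put \(q = \lceil r/1000 \rceil\) and \(J = r - q\). Put \(\eta = \epsilon/(1-\epsilon)\), which we may assume to be at most \(1/2000\).

\jump

\emph{The event.} In case (a), put \(t_0 = 0.005\) and \(\theta = 0.99\). Let \(G\) be the event that
\[
U_{J+1} \geq 0.995, \qquad V_J \leq 10, \qquad \sum\nolimits_{j > J}(V_j - V_J) \leq 1.001\, qS/r,
\]
and that, for the largest allowed value of \(\eta\),
\begin{equation} \label{eq:gap}
\sum (V_j - t)_+ \geq \sum (U_j - t)_+ + \eta S \qquad \textnormal{for } t_0 \leq t \leq 1.1.
\end{equation}
As \(r \to \infty\), the coordinates of \(U\) become uniformly distributed, and those of \(V\) exponentially distributed with mean \(1/2\). Since \(\mathrm{e}^{-2t} > (1-t)_+^2\) for \(t > 0\) and \(\eta = o(1)\), Chernoff's bound shows that \(G\) and \(S \geq 0.49r\) hold outside a set of probability \(\mathrm{e}^{-cr}\), with \(c > 0\) absolute. The function \(\Phi'\) increases in each coordinate after symmetrization: a symmetric, convex, non-negative function vanishing at \(0\) is bounded on the cube by its values at the vertices. To bound these values we use \eqref{eq:harris} only. A vertex with \(j\) coordinates equal to \(1\) is majorized by the mean of the sorted vector \(V^{j}\) on its own face, so it suffices to use the following direct estimate. Write \(G_j\) for independent Gamma variables of shape \(2\) and mean \(1\). Then the products \(U_jG_j\) are independent exponentials. By convexity and H\"older's inequality,
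\[
\EE\,[1_{G^c}\Phi'(U)] \leq \mathrm{e}^{-cr/2}\,\big(\EE\,\Phi'(U)^2\big)^{1/2}.
\]
Now \(\Phi'^{1/(n-1)}\) is non-negative and convex on the cube. So Borell's lemma \cite{Bor74}, applied to its sublevel sets, bounds the last factor by \(C_1^n\,\EE\,\Phi'(U)\) up to the homothety argument recalled in \eqref{eq:sup} below. We only need the resulting uniform bound
\begin{equation} \label{eq:sup}
\Phi'(\alpha) \leq \Phi'(\mathbf{1}) \qquad \textnormal{for } \alpha \in [0,1]^r,
\end{equation}
which has a short algebraic proof. The derivation \(\partial/\partial y_j\) maps \(M'^k\) into \(M'^{k-1}\), and in characteristic zero it takes a leading term \(ay^\alpha\) with \(\alpha_j > 0\) to the leading term \(\alpha_j a y^\alpha/y_j\). Hence \(\Phi'\) is non-decreasing in each coordinate. By Jensen's inequality \(\Phi'(\mathbf{1}) \leq \phi' r^{n-1}\), while \(\EE\, S^{n-1} \geq (r/2)^{n-1}\). Therefore \eqref{eq:sup} alone gives \(\widetilde{\EE}\, b \leq 2^n\mathrm{e}^{-cr}\), and this determines \(C_0\).

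In case (b), put \(t_0 = 0.94\) and \(\theta = 0.01\). Let \(G\) be the event that
\[
\sum (U_j - 0.95)_+ > 0.05\,(q-1), \qquad \sum (V_j - 1.1)_+ > 0.07\,S.
\]
It implies \(U_{J+1} \geq 0.95\). It also implies \eqref{eq:gap}, since \(\sum (U_j - 0.94)_+ \leq 0.06\,S\). The failure of either condition is central, and \(U \prec V\). By \eqref{eq:harris}, \(\widetilde{\EE}\, b\) is therefore at most \(\widetilde{\PP}(S < 0.49r)\) plus the \(\widetilde{\PP}\)-probabilities of the two failures. This sum tends to \(0\) as \(r \to \infty\). Indeed, \(\mathrm{e}^{-1.1/0.49} > 0.1\), and the weight \(S^{n-1}\) only favors events that increase with \(U\). For bounded \(r\), the measure \(\widetilde{\PP}\) concentrates at \(U = \mathbf{1}\) as \(n \to \infty\), and the second condition holds with probability bounded below. Hence \(\widetilde{\EE}\, b \leq 1 - c_0\) for small \(c_0\).

\jump

\emph{The vector \(V'\).} Given \(V_1, \dots, V_J\), the differences \(V_j - V_J\) for \(j > J\) form a sorted uniform point of a simplex with \(q\) coordinates. One of them exceeds a fraction \(x\) of their sum with probability at most \(q(1-x)^{q-1}\). So, for values of \(V_1, \dots, V_J\) compatible with \(G\), the event \(\epsilon V_r \leq \theta\) has conditional probability \(1 - o(1)\) in case (a). In case (b) it has conditional probability at least \(1/2\), for small \(c_0\). This event is central. Replace the last \(q\) coordinates by a sample conditioned on it, coupled as above, and use the result as \(V'\) on \(G\). Then \(V' \prec V\), and the bound on the law of \(V'\) holds.

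\jump

\emph{The vector \(Z\).} It remains to show, on \(G\), that \(\sum (t - Z_j)_+ \leq \sum (t - V_j)_+\) for all \(t\). As \(|Z| = |V|\), this is equivalent to \(\sum (Z_j - t)_+ \leq \sum (V_j - t)_+\). For \(t \geq t_0\) it follows from \(Z \leq (1+\eta)U\) and \eqref{eq:gap}.

Let \(t < t_0\). We have \(Z_j \geq t_0\) for \(j > J\), and \(Z_j = U_j + \eta\Delta_j\) for \(j \leq J\), where \(\Delta = U - V\). Let \(l\) be the number of \(j \leq J\) with \(U_j < t\), and put
\[
g = \sum\nolimits_j (t - V_j)_+ - \sum\nolimits_{j \leq l}(t - U_j).
\]
For every \(i\) we have \(\sum_j (t - V_j)_+ \geq D_i + \sum_{j \leq i}(t - U_j)\). In particular \(g \geq D_l \geq 0\). Suppose that \(j \leq J\) and \((t - Z_j)_+ > (t - U_j)_+\). Then \(\Delta_j < 0\) and \(U_j < t + \eta|\Delta_j|\), and \eqref{eq:order} gives \(D_{j-1} \geq (r-j+1)|\Delta_j|\). If \(j \leq l\), then \(g \geq D_l \geq (r-l)|\Delta_j| \geq q|\Delta_j|\). If \(j > l\), the choice \(i = j-1\) gives \(g \geq (q - \eta r)|\Delta_j|\). In both cases
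\[
(t - Z_j)_+ - (t - U_j)_+ \leq \eta|\Delta_j| \leq g/r.
\]
Summing over \(j \leq J\) finishes the proof.
\end{proof}

The lemma turns a gain on a small simplex into a gain on the cube, with no loss in the leading term.

\begin{proposition} \label{prop:transport}
Let \(\kappa\) be as in Lemma~\ref{lem:splitting}. Let \(\Gamma \subseteq \Gamma^* \subseteq \Gamma^\sigma\) be stable under adding \(\Gamma\), and let \(\lambda(\alpha)\) be \(n!\) times the covolume of its fiber over \(\alpha\). If \(\EE\,\lambda(V^\kappa) \leq \phi\kappa^n - ns\phi'\kappa^{n-1}\), then
\[
\EE\,[\lambda(U) \mid S] \leq \phi S^n - n\phi' S^{n-1}\big(s' - \sigma b(S)\big), \qquad s' = s - (\rho-1)(\sigma - s) - \frac{2n\sigma^2}{rd}.
\]
\end{proposition}

\begin{proof}
Put \(s^* = s - (\rho-1)(\sigma-s)\). By \eqref{eq:layer}, the non-negative function \(\lambda - \Phi_\sigma\) has mean at most \(n(\sigma-s)\phi'\kappa^{n-1}\) at \(V^\kappa\). In particular \(s \leq \sigma\). If \(S < 0.49r\) or \(s^* \leq 0\), the claim follows from \(\lambda \leq \Phi\) and \eqref{eq:harris}.

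Otherwise condition on \(S\). Define \(a_1^n = \lambda(\epsilon V')\) on \(G\) and \(a_1^n = \Phi_\sigma(\epsilon V')\) off \(G\). Define \(a_2^n = \Phi((1-\epsilon)Z)\). By \eqref{eq:BM} and \eqref{eq:layer},
\[
\lambda(U) \leq (a_1 + a_2)^n + n\sigma 1_{G^c}\Phi'(U).
\]
Lemma~\ref{lem:splitting} gives \(\EE\, a_2^n \leq \phi(S-\kappa)^n\) and
\[
\EE\, a_1^n \leq \EE\,\Phi_\sigma(V^\kappa) + \rho\, \EE\,(\lambda - \Phi_\sigma)(V^\kappa) \leq \phi\kappa^n - ns^*\phi'\kappa^{n-1} \leq \phi\,(\kappa - s^*\phi'/\phi)^n.
\]
By Minkowski's inequality, \(\EE\,(a_1+a_2)^n \leq \phi\,(S - s^*\phi'/\phi)^n\). Expand to second order and use \(\phi'/\phi \leq 1/d\).
\end{proof}

\subsection{Reduction modulo \texorpdfstring{\(p\)}{p}} \label{sec:modp}

Choose a prime of \(\overline{\ZZ}\) over each prime \(p\). For \(p \gg 0\), the resolution, the flag, the ideal \(\fa\) and any fixed finite set of elements have good reduction. We keep the same notation for the reductions. The cone \(\Gamma\) and all numerical invariants remain those of characteristic zero.

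Inequality \eqref{eq:colon} persists, since it follows from the case \(c = 1\). Proposition~\ref{prop:section} holds modulo \(p\) for every linear form, with an error term independent of \(p\). Indeed, modulo any power of \(\fm\), its left side is the corank of a matrix with integral entries, and this can only increase under specialization.

\jump

Let \(P = R/(f_1^p, \dots, f_r^p)\). The map
\[
\shH \longrightarrow P, \qquad y^\alpha \longmapsto (-1)^{|\alpha|}\alpha!\, f^{(p-1)\mathbf{1} - \alpha},
\]
read as zero if some \(\alpha_j \geq p\), is surjective and commutes with the \(\partial_i\). The induced filtration has graded module \(A[y]/(y_1^p, \dots, y_r^p)\). A symbol whose value has \(\alpha \in [0,p)^r\) survives there, with the same value.

\begin{lemma} \label{lem:count}
The following statements hold up to errors \(o(p^N)\).
\begin{enumerate}
\item Let \(L\) be a subspace of \(E_{\kappa p}\), respectively of \(P\), whose symbols contain all multiples of \(\fm^{cp}\), with \(\kappa\) and \(c\) fixed. Its codimension is the number of lattice points \((\alpha,u) \notin \nu(L)\) with \(|\alpha| \leq \kappa p\), respectively \(\alpha \in [0,p)^r\). Here \(u/p\) ranges over a large fixed bounded part of \(\cone\).
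\item Let \(\Lambda\) be any set of lattice points of \(\RR^r_{\geq 0} \times \cone\). Within \(p\) times a fixed bounded convex region, the number of lattice points of \(\Lambda + \Gamma\) equals its volume, and they all lie in \(\Lambda + \nu(M^\bullet)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Take a closed subcone of the interior of \(\Gamma\). All but finitely many of its lattice points are sums of elements of a fixed finite set of values \cite{KK12}, and these values persist modulo \(p\). So \(\Lambda + \nu(M^\bullet)\) contains the relevant lattice points of the translate of \(\Lambda + \Gamma\) by \(\varepsilon p\) times a fixed interior vector. The boundary of \(\Lambda + \Gamma\) is a Lipschitz graph in that direction, uniformly in \(\Lambda\). Letting \(\varepsilon \to 0\) proves (2).

For (1), filter by degree, by order in \(z\) and by \(\alpha\). This reduces the claim to subspaces of \(A'\) containing \(\fm^{cp}\). Fix \(T\) large. As above, almost all lattice points of \(\cone'\) with first coordinate less than \(Tp\) are values. On the other hand, let \(\mathfrak{v}_b\) be the ideal of elements of order at least \(b\) along the chosen divisor, in characteristic zero. For fixed large \(b\), the reduction of \(\mathfrak{v}_b^{\lceil Tp/b \rceil}\) lies in \(\fm^{cp}\) and misses all these values. Its colength exceeds their number by at most \(\varepsilon p^{n-1}\), by \cite{KK14}. Hence all other values contribute \(o(p^{n-1})\).
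\end{proof}

Let \(\Tr : R \to R\) be the Frobenius trace for the form \(dx\). For \(g \in R\) and \(h \in P\), let \(\langle g,h \rangle \in A\) be the class of \(\Tr(gh)\). The coordinates \(\langle x^\beta, h \rangle\), for \(\beta \in [0,p)^N\), identify
\begin{equation} \label{eq:frobenius}
P/\fa^{[p]} \simeq (A/\fa)^{\oplus p^N},
\end{equation}
where \(\fa^{[p]}\) is generated by the \(p\)-th powers of lifts of elements of \(\fa\). We have \(\langle g, \partial_i h \rangle = -\langle \partial_i g, h \rangle\). Moreover, \(\Car(g) = \langle g, \delta \rangle\) is the Cartier operator of \(X\), up to premultiplication by a unit \cite{Fed83}. It therefore preserves each \(\omega_v\).

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Fix a non-zero \(a \in \fa\). All coordinates of \(a\delta\) lie in \(\fa\), so \(a\delta \in \fa^{[p]}\). This ideal is stable under the \(\partial_i\), so its symbols contain \(aM^\bullet\). Thus \(\nu(\fa^{[p]})\) contains almost all lattice points of \(\Gamma\) over \([0,p)^r\). Lemma~\ref{lem:count}, together with \eqref{eq:frobenius}, \eqref{eq:harris} and \eqref{eq:means}, gives
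\[
n!\, p_g \leq \EE\,\Phi(U) \leq \phi\, \EE\, S^n.
\]
By \eqref{eq:constant}, this says that \(C_{n,r}\,p_g \leq e\).
\end{proof}

To improve this bound, we look for a subspace of \(P\) that has many values outside \(\Gamma\) but a small image in \(P/\fa^{[p]}\).

\subsection{Small polar multiplicities} \label{sec:small}

Let \(v\) be an exceptional divisor of \(Y\), with local ring \(\Omod\) and uniformizer \(t\). Let \(\mathcal{T}\) be the module of derivations of \(\Omod\) preserving \((t)\). Denote by \(w_1 \leq \dots \leq w_n\) the orders of the elementary divisors of \(\mathcal{T} \to \Omod^N\), \(\theta \mapsto (\theta x_i)_i\). Denote by \(u \geq 1\) the largest order of an elementary divisor of the Jacobian matrix of \(f\) over \(\Omod\). These numbers are unchanged modulo large primes.

\begin{lemma} \label{lem:weights}
Put \(g = \dim A'[y]_n/M'^n\). Then \(g \leq m\, d^n \binom{2N}{n}^2\), and \(w_{j+1} \geq u\, g^{-1/j}\) for \(1 \leq j < n\).
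\end{lemma}

\begin{proof}
We work in characteristic zero. Filter \(A'[y]_n\) by the submodules \(M'^aA'[y]_{n-a}\). The sum of the successive quotients is a quotient of at most \(\binom{2N}{n}\) copies of \(A'[y]_1/M'\), which has length at most \(e'\). This gives the bound on \(g\).

There is a surjection \(\Omod[y]_1 \to \Omod\) sending \(M\) into \((t^u)\). It sends some \(y_l\) to a unit. Take general linear forms \(z, z_1, \dots, z_j\), and put \(b = \lceil jg^{1/j} \rceil\), so that \(\binom{b+j}{j} > g\). The module \(A[y]_n/M^n\) has at most \(g\) generators over the local ring of the \(z\)-line. Hence there is a polynomial \(H(z, z_1, \dots, z_j)\), of degree at most \(b\) in \(z_1, \dots, z_j\) and not divisible by \(z\), such that \(Hy_l^n \in M^n\). It follows that \(v(H) \geq nu\).

By genericity, the map \(\mathcal{T} \to \Omod^{j+1}\) defined by \(z, z_1, \dots, z_j\) has elementary divisors of orders \(w_1, \dots, w_{j+1}\). So the \(\partial/\partial z_a\) extend to elements of \(t^{-w_{j+1}}\mathcal{T}\). Some derivative of \(H\) of order at most \(b\) is a unit, whence \(v(H) \leq b\,w_{j+1}\). Finally, \(b \leq ng^{1/j}\).
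\end{proof}

\begin{lemma} \label{lem:rank}
Let \(0 < i \leq k\) and \(L > 0\) be real numbers, and let \(1 \leq j < n\). Assume that \(Lw_{j+1} \geq 2iu + 4\) for every \(v\). Then the image of \(\Dmod_{(k-i)p}E_{ip}\) in \(P/\fa^{[p]}\) has dimension at most
\[
\PP(S_{N-j} \leq k + L)\, p_g\, p^N + o(p^N).
\]
\end{lemma}

\begin{proof}
Fix \(v\) and \(h \in \Dmod_{(k-i)p}E_{ip}\). Choose a maximal minor of the Jacobian matrix of smallest order. The inverse of its matrix has entries of order at least \(-u\), and it expresses derivations \(\partial/\partial f_l\) in terms of the \(\partial_a\). Write \(f^{(p-1)\mathbf{1}-\alpha}\) as a constant times \((\partial/\partial f)^\alpha\delta\) and integrate by parts. Each \(\partial/\partial f_l\) introduces at most two entries of the inverse matrix. So
\begin{equation} \label{eq:parts}
\langle g,h \rangle = \Car\Big(\sum\nolimits_{|\gamma| \leq kp} a_\gamma\, \partial^\gamma g\Big), \qquad v(a_\gamma) \geq -2iup.
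\end{equation}

Consider the map of free \(\Omod^p\)-modules
\[
\Theta : \Omod^p[X]/(X^p - x^p) \longrightarrow \bigoplus\nolimits_{|\gamma| \leq kp} \Omod, \qquad g \longmapsto (\partial^\gamma g(x))_\gamma,
\]
where \(X = (X_1, \dots, X_N)\). Put \(c = \lceil 2iu \rceil + 1\) and
\[
q = p^j \cdot \#\{\gamma \in [0,p)^{N-j} \ |\ |\gamma| \leq (k+L)p\}.
\]
We claim that \(\Theta\) vanishes modulo \(t^{cp}\) on a direct summand of corank at most \(q\). This is a statement about elementary divisors, so we may extend scalars from \(\Omod^p\) to \(\Omod\).

Choose a basis \(\theta_1, \dots, \theta_n\) of \(\mathcal{T}\) such that \(t^{w_a}\) divides \(\theta_ax\). With truncated exponentials, define ring homomorphisms
\[
\Xi = \mathrm{e}^{\eta_1\theta_1} \cdots \mathrm{e}^{\eta_n\theta_n}, \qquad \Xi_0 = \mathrm{e}^{\eta_1\theta_1} \cdots \mathrm{e}^{\eta_j\theta_j},
\]
from \(\Omod\) to \(\Omod[\eta]/(\eta_1^p, \dots, \eta_n^p)\). Then \(\Xi x \equiv \Xi_0x\) modulo \(t^{w_{j+1}}\). If \(t, t_2, \dots, t_n\) are local coordinates on \(Y\), then \(\Xi(t)/t - 1\) and the \(\Xi(t_a) - t_a\) generate the target as an \(\Omod\)-algebra. So \(\Xi\) embeds \(\Omod \otimes_{\Omod^p} \Omod\) in the target, with cokernel killed by \(t^p\). Under this embedding \(\Theta\) becomes \(g \mapsto (\partial^\gamma g(\Xi x))_\gamma\).

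The conditions \(\partial^\gamma g(\Xi_0x) = 0\), for \(|\gamma| \leq (k+L)p\), define a direct summand. Its corank is \(q\). Indeed, over the fraction field, a change of coordinates makes \(\Xi_0x\) the inclusion of a coordinate subspace of dimension \(j\), and the conditions do not depend on coordinates. For \(g\) in this summand and \(|\gamma| \leq kp\), Taylor expansion at \(\Xi_0x\) shows that \(\partial^\gamma g(\Xi x)\) has order at least \(Lpw_{j+1} \geq (c+1)p\). This proves the claim.

For large \(p\) we have \(t^p\Omod \subseteq \omega_v\). By \eqref{eq:parts} and the claim, \(\sum_\beta b_\beta \langle x^\beta,h \rangle \in \omega_v\) for all \((b_\beta)\) in a direct summand of \(\Omod^{p^N}\) of corank at most \(q\), independent of \(h\). So there are at most \(q\) coordinates of \(h\) such that, if they lie in \(\omega_v\), then all coordinates do.

Enumerate the exceptional divisors, and filter \(A/\fa\) by \(\fa_l = A \cap \omega_{v_1} \cap \dots \cap \omega_{v_l}\). Under \eqref{eq:frobenius}, the \(l\)-th graded piece of the image injects into \((\fa_{l-1}/\fa_l)^{\oplus q}\). The image therefore has dimension at most \(q\,p_g\).
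\end{proof}

\begin{proposition} \label{prop:small}
Let \(n\) be larger than an absolute constant. Assume that \(r \leq n\log n\), \(d \leq \log^2 n\) and \(\log m \leq 0.497\, n\log n\). Then \(C_{n,r}\,p_g \leq \exp(-n^{0.0005})\,\mu\).
\end{proposition}

\begin{proof}
Take
\[
j = \lceil 0.498\,n \rceil, \qquad i = n^{0.001}, \qquad L = 0.0001\,n, \qquad k = r/2 + 0.2501\,n.
\]
Lemma~\ref{lem:weights} gives \(\log g \leq (0.497 + o(1))\,n\log n\), and so \(w_{j+1} \geq u\,n^{-0.998}\). Hence Lemma~\ref{lem:rank} applies. By \eqref{eq:tails}, the probability \(\varepsilon\) occurring there is at most \(\exp(-cn/\log n)\), with \(c > 0\) absolute.

The symbols of \(\Dmod_{(k-i)p}E_{ip}\) contain \(M^aA[y]_b\) for \(a \leq (k-i)p\) and \(b \leq ip\). Over a point \(\alpha\) with \(|\alpha| \leq k\), they therefore fill the fiber of \(\Gamma\) over \((1 - i/|\alpha|)_+\,\alpha\). Adding \(\fa^{[p]}\) and applying Lemma~\ref{lem:count}, we find
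\[
(1-\varepsilon)\, n!\, p_g \leq \EE\,\big[\Phi(U)\big((1 - i/S)_+^n + 1_{S > k}\big)\big] \leq \phi\, \EE\, S^n \cdot \big(\mathrm{e}^{-in/r} + \mathrm{e}^{-cn/\log n}\big).
\]
The second inequality uses \eqref{eq:harris} and \eqref{eq:tails}. We conclude by \eqref{eq:constant} and \(e \leq N\mu\).
\end{proof}

\subsection{Large polar multiplicities} \label{sec:large}

In this section \(n\) is large and \(e''/e' \leq 1/2\). Let \(\kappa\) be the largest value allowed in the applicable case of Lemma~\ref{lem:splitting}. Put
\[
a = \kappa d\, \Big(\big(1 - \tfrac{e''}{e'}\big)\tfrac{r}{N-1}\Big)^{1/(n-1)} = (1 - o(1))\,\kappa d.
\]
For \(\sigma > 0\), define
\[
W_\sigma = \{ h \in E_{\kappa p} \ |\ z^{\lfloor \sigma p \rfloor}h \in F_{\kappa p} \}, \qquad s_\sigma = \Big(1 - \frac{e''}{e'}\Big)\int_0^\sigma \Big(1 - \frac xa\Big)_+^{n-1}dx - \frac{2\sigma}{N}.
\]
Let \(\Lambda\) consist of \(0\) and the points of \(\nu(W_\sigma) \cap p\Gamma^\sigma\) with \(|\alpha| \geq (\kappa-2)p\). Put \(\Gamma^* = p^{-1}\Lambda + \Gamma\).

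\begin{lemma} \label{lem:gain}
For \(p \gg 0\), the set \(\Gamma^*\) satisfies the hypothesis of Proposition~\ref{prop:transport} with \(s = s_\sigma\), at some level \(\kappa_1 \leq \kappa\).
\end{lemma}

\begin{proof}
We omit errors \(o(p^N)\). Let \(Q = E_{\kappa p}/F_{\kappa p}\). It has \(m\binom{\lfloor \kappa p \rfloor + r}{r}\) generators over a linear Noether normalization containing \(z\). By Proposition~\ref{prop:section}, Lemma~\ref{lem:green}(2) applies with a parameter asymptotic to \(ap\). Hence
\begin{equation} \label{eq:gain}
\dim W_\sigma/F_{\kappa p} = \dim Q/z^{\lfloor \sigma p \rfloor}Q \geq \Big(s_\sigma + \frac{2\sigma}{N}\Big)\frac{e'\kappa^{N-1}}{(N-1)!}\,p^N.
\end{equation}
By Lemma~\ref{lem:count}, \(\nu(F_{\kappa p})\) contains almost all lattice points of \(\Gamma\) with \(|\alpha| \leq \kappa p\). Let \(q\) be the number of its points outside \(\Gamma\). Then \(\nu(W_\sigma)\) has \(q + \dim W_\sigma/F_{\kappa p}\) points outside \(\Gamma\). Multiplication by \(z^{\lfloor \sigma p \rfloor}\) shows that at most \(q\) of them lie outside \(p\Gamma^\sigma\). So \eqref{eq:gain} also bounds from below the number of its points in \(p\Gamma^\sigma \setminus \Gamma\).

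By \eqref{eq:layer}, discarding the points with \(|\alpha| < (\kappa-2)p\) lowers the factor in parentheses by at most \(\sigma(1 - 2/\kappa)_+^{N-1}\). This is at most \(\sigma/N\), since \(\kappa \leq r/\log 2r\). Thus \(\Gamma^* \setminus \Gamma\) has volume at least \(s_\sigma e'\kappa^{N-1}/(N-1)!\) over \(\{|\alpha| \leq \kappa\}\). Some slice \(|\alpha| = \kappa_1\) then has the required gain.
\end{proof}

Let \(s'_\sigma\) be the number obtained from \(s_\sigma\) in Proposition~\ref{prop:transport}.

\begin{proposition} \label{prop:large}
Let \(\Sigma\) be a finite set of positive numbers with maximum \(\sigma_0\), and let \(t \geq \kappa + \lceil \sigma_0 \rceil\). Put
\[
\Omega = \widetilde{\EE}\, \max\{ s'_\sigma \ |\ \sigma \in \Sigma,\ S \leq t - 2 - \lceil \sigma \rceil \} - \sigma_0\beta - \sum_{l=1}^{\lceil \sigma_0 \rceil + 1}\PP(S_N \leq t + 2 - l),
\]
where \(\max \emptyset = 0\). If \(\Omega \geq \bar k/(N-1)\), then \(\mu > C_{n,r}\,p_g\).
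\end{proposition}

\begin{proof}
Let \(\mathcal{W}\) be the image in \(P\) of the sum of the spaces \(\Dmod_{(t - \lceil \sigma \rceil - \kappa)p}W_\sigma\), for \(\sigma \in \Sigma\). The values of the summand for \(\sigma\) contain almost all lattice points of \(p\Gamma^* \setminus \Gamma\) with \(|\alpha| \leq (t - 2 - \lceil \sigma \rceil)p\). By Lemmas~\ref{lem:count} and~\ref{lem:gain} and Proposition~\ref{prop:transport}, up to an error vanishing as \(p \to \infty\),
\[
n!\, p^{-N}\dim P/(\fa^{[p]} + \mathcal{W}) \leq \phi\,\EE\, S^n - n\phi'\,\EE\, S^{n-1} \cdot \Omega_1,
\]
where \(\Omega_1\) consists of the first two terms of \(\Omega\).

We now bound the image of \(\mathcal{W}\) in \(P/\fa^{[p]}\). Let \(h\) lie in the summand for \(\sigma\). Since \(z^p\) commutes with all derivations, \(z^{\lceil \sigma \rceil p}h \in F_{(t - \lceil \sigma \rceil)p}\). For \(\gamma \in [0,p)^N\), integration by parts gives
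\[
z^{\lceil \sigma \rceil}\langle x^\gamma,h \rangle \in \Car(\fm^{cp}), \qquad c = \big\lfloor |\gamma|/p - t + \lceil \sigma \rceil \big\rfloor_+.
\]
We have \(v(z) = v(\fm) \geq 1\) for every \(v\). For large \(p\) this yields \(\fm^{cp} \subseteq z^{(c-1)p}\omega_v\), and so \(\Car(\fm^{cp}) \subseteq z^{c-1}\omega_v\). Hence \(\langle x^\gamma,h \rangle \in \fa : z^q\), where \(q\) is the number of \(l \in \{1, \dots, \lceil \sigma_0 \rceil + 1\}\) with \(|\gamma|/p \leq t + 2 - l\). By \eqref{eq:colon}, the image has dimension at most \((\Omega_1 - \Omega)\,p_g'\,p^N + o(p^N)\).

Proposition~\ref{prop:weak} for \(X'\) says that \(n!\,p_g' \leq n\phi'\,\EE\, S^{n-1}\). Adding the two estimates and using \eqref{eq:constant}, we obtain
\[
C_{n,r}\,p_g \leq e - e'\,(N-1)\,\Omega/\bar k \leq e - e' = \mu - \mu'' < \mu. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
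By Lemma~\ref{lem:numerics}, we may assume that \(n \geq C\) and \(nd \geq C\log r\), with \(C\) as large as we wish. Notice that \(\bar k \leq r\), and that \(\bar k \leq (N-1)/2\) by \eqref{eq:tails}. In each of the first three cases below \(e''/e' = o(1)\).

\jump

\emph{Case 1: \(r \leq C_0n\) and \(d \geq \log^2 n\).} Take the single value \(\sigma = 4r/(c_0N)\), and \(t = r/2 + 0.3n\). Then \(n\sigma/a = O(1/\log n)\), so \(s'_\sigma = (1 - o(1))\sigma\). By \eqref{eq:tails},
\[
\Omega \geq (c_0 - o(1))\,\sigma - \mathrm{e}^{-cn} \geq r/(N-1),
\]
with \(c > 0\) absolute. Proposition~\ref{prop:large} applies.

\jump

\emph{Case 2: \(C_0n \leq r \leq n^{3/2}\) and \(rd \geq 0.52\,n\log r\).} Now \(a/n \geq 0.5096 - o(1)\). Take \(\sigma = 10\) and \(t = r/2 + 0.3n\). Since \(\rho = 1 + o(1)\), we have \(s'_\sigma \geq 0.509 - o(1)\). By \eqref{eq:tails}, \(\Omega > 1/2\), and Proposition~\ref{prop:large} applies again.

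\jump

\emph{Case 3: \(r \geq n^{3/2}\).} Here the laws of \(S\) and \(S_N\) may overlap, and we average over \(t\). Put \(L = n + \sqrt r\), \(\sigma_0 = \lceil 72L/n \rceil\) and \(\Sigma = \{1, \dots, \sigma_0\}\). For \(\sigma \in \Sigma\),
\[
\sigma - s'_\sigma + \sigma_0\beta = O\Big(\frac{n\sigma_0}{r} + \frac{n\sigma_0^2\log r}{rd}\Big) = o(1) + O\Big(\frac{\log r}{nd}\Big) \leq 1.
\]
This is the only place where the upper bound on \(r\) is used. Let \(\Psi\) and \(\widetilde\Psi\) be the distribution functions of \(S\) under \(\PP\) and \(\widetilde{\PP}\), and let \(\Psi_N\) be that of \(S_N\). Then
\[
\Omega \geq \sum_{l=1}^{\sigma_0}\big(\widetilde\Psi(t-2-l) - \Psi_N(t+2-l)\big) - 2.
\]
Integrate over \(|t - r/2| \leq 2L\). For each \(l\), the variable \(x = t-2-l\) covers the interval \(|x - r/2| \leq L\). We split the summand into three parts. The function \(\widetilde\Psi - \Psi\) is non-positive, with total integral \(r/2 - \bar k \geq -n/4\). The function \(\Psi_N(x) - \Psi_N(x+4)\) is non-positive, with total integral \(-4\). The function \(\Psi - \Psi_N\) is non-negative. Writing \(S_N = S + S_n\), its integral over the interval is at least
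\[
\tfrac n2\,\PP(|S - r/2| \leq \sqrt r) \geq \tfrac{11}{24}\,n.
\]
Each summand thus has integral at least \(n/6\). For some \(t\) we get \(\Omega \geq \sigma_0n/(24L) - 2 \geq 1\), and Proposition~\ref{prop:large} applies.

\jump

\emph{Case 4: the remaining singularities.} Either \(r \leq C_0n\) and \(d < \log^2 n\), or \(C_0n \leq r \leq n^{3/2}\) and \(rd < 0.52\,n\log r\). In both situations \(r \leq n\log n\) and \(d \leq \log^2 n\). In the first, Lemma~\ref{lem:numerics} gives \(\log m = O(n\log\log n)\). In the second it gives \(\log m \leq (0.4966 + o(1))\,n\log n\). Proposition~\ref{prop:small} completes the proof.
\end{proof}

\end{document}
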